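\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\SSS}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathcal N}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\ins}{\vartriangleleft}
\newcommand{\inseq}{\trianglelefteq}
\newcommand{\GM}{{\rm GM}}
\newcommand{\FS}{{\rm FS}}
\newcommand{\Col}{{\rm Col}}

\begin{document}

\title[The approachability ideal at consecutive cardinals]{Guessing models and the approachability ideal at consecutive cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}
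\keywords{approachability ideal, guessing models, side conditions}
\subjclass[2020]{03E35, 03E55, 03E05}

\begin{abstract}
From infinitely many greatly Mahlo cardinals we obtain a model in which, for all $n\geq1$ simultaneously, $I[\omega_{n+1}]$ contains no stationary set of ordinals of cofinality $\omega_n$. From an inaccessible limit of greatly Mahlo cardinals we obtain the corresponding statement for the double successors of all regular cardinals. From two supercompact cardinals we obtain, for any given $n\geq 1$, a model of $\GM^+(\omega_{n+2},\omega_n)$ in which the statement holds for each of $I[\omega_2],\dots,I[\omega_{n+1}]$. The case $n=1$ is the theorem of Mohammadpour and Veli\v{c}kovi\'c.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\mu$ be a regular uncountable cardinal. Shelah \cite{Sh} proved that the ordinals of cofinality less than $\mu$ form a set in the approachability ideal $I[\mu^+]$. He asked whether this ideal can be \emph{trivial}, by which we mean that it contains no stationary set of ordinals of cofinality $\mu$. Mitchell \cite{Mi09} forced $I[\omega_2]$ to be trivial, starting with a greatly Mahlo cardinal, and remarked that the same can be done at the double successor of any one regular cardinal. By a theorem of Shelah the hypothesis is necessary, see \cite{Mi04}. Gilton and Krueger \cite{GK} gave a second proof.

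Guessing models were introduced by Viale and Wei\ss\ \cite{VW}. Mohammadpour and Veli\v{c}kovi\'c \cite{MV} used them to formulate the principle $\GM^+(\omega_3,\omega_1)$, which implies the tree property at $\omega_2$ and $\omega_3$ and the triviality of $I[\omega_2]$. They forced it from two supercompact cardinals. An indestructible version appears in \cite{MV2}, and higher analogues are discussed in \cite[\S5]{Mo}.

Each of these constructions trivializes one ideal. Mitchell's uses a square sequence, which makes the next ideal improper, and the problem of making $I[\omega_2]$ and $I[\omega_3]$ trivial together is raised in the introduction of \cite{MV}. The mere failure of the approachability property can be arranged on long intervals of cardinals \cite{Un}, but we know of no earlier model with two consecutive trivial ideals.

We solve this problem, and show that the conclusion of Mitchell's theorem can hold at the double successors of all regular cardinals at once (Theorem \ref{mainA}). We also extend the main theorem of \cite{MV}, without changing its hypotheses, to $\GM^+(\omega_{n+2},\omega_n)$ together with the triviality of $I[\omega_2],\dots,I[\omega_{n+1}]$ (Theorem \ref{mainB}).

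Both results come from one forcing, which has side conditions of a single type. It trivializes $I[\mu^+]$ while $\mu$ is still a Mahlo cardinal of the ground model. The cardinals below $\mu$ are collapsed by another factor, which may be a copy of the same forcing working on the previous ideal. As in Mitchell's first collapse \cite{Mi72}, a condition has a Cohen part and a closed part consisting of names, and we analyze it through a product, following Abraham \cite{Ab}. The Cohen part is an Easton product below $\mu$. It can therefore set any number less than $\mu$ of bits at once, and this allows us to switch between two names inside all side conditions simultaneously. The idea of having one chain of models at each level, and the use of Magidor models, are taken from \cite{MV}, which builds on \cite{Mi09} and \cite{Ne}. Strong properness is due to Mitchell \cite{Mi05}, and our proof of the approximation property descends from the splitting arguments of \cite{Ha} and \cite{Mi06}.

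We do not obtain $\GM^+$ at two consecutive cardinals. Indeed, our forcing for $I[\omega_3]$ adds a weak Kurepa tree on $\omega_1$, and so destroys $\GM(\omega_2,\omega_1)$. We also leave open the case of $I[\sigma^{++}]$ for singular $\sigma$.

In \S1 we give the definitions and state the theorems. In \S2 we develop the names used in our conditions, and in \S3 we define and study the forcing. The two theorems are proved in \S4 and \S5.

\section{Preliminaries}

If $\bar d=(d_\xi:\xi<\kappa)$ is a sequence of bounded subsets of a regular cardinal $\kappa$, then $B(\bar d)$ is the set of $\delta<\kappa$ having a cofinal subset $c$ of order type less than $\delta$ whose proper initial segments are all among the $d_\xi$, $\xi<\delta$. The ideal $I[\kappa]$ is generated by these sets and the nonstationary sets.

The following notions are from \cite{VW} and \cite{MV}.

\begin{definition}
Let $\mu$ be regular and uncountable. A model $M$ is \emph{$\mu$-guessing} if the following holds. Whenever $x\subseteq M$ is included in an element of $M$, and $x\cap y\in M$ for all $y\in M\cap\mathcal P_\mu(M)$, there is $g\in M$ with $x=g\cap M$. A model of size $\mu^+$ is \emph{strongly $\mu$-guessing} if it is the union of an increasing $\mu^+$-chain of $\mu$-guessing models of size $\mu$ which is continuous at points of cofinality $\mu$.
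\begin{enumerate}
\item $\GM(\mu^+,\mu)$ says that, for all large regular $\theta$, the $\mu$-guessing $M\prec H_\theta$ are stationary in $\mathcal P_{\mu^+}(H_\theta)$.
\item $\GM^+(\mu^{++},\mu)$ says that, for all large regular $\theta$, the strongly $\mu$-guessing $M\prec H_\theta$ are stationary in $\mathcal P_{\mu^{++}}(H_\theta)$.
\item $\FS(\mu^+,\mu)$ says that for each $X\in H_{\mu^{++}}$ there is a family of $\mu$-guessing models of size $\mu$ containing $X$ whose traces on $\mu^+$ form a $\mu$-closed unbounded subset of $\mu^+$.
\end{enumerate}
\end{definition}

By \cite[\S1]{MV}, $\FS(\mu^+,\mu)$ implies that $I[\mu^+]$ is trivial. We also use the following standard criterion, see \cite{CK}. A model $M\supseteq\mu+1$ is $\mu$-guessing if its transitive collapse $\overline M$ has the \emph{$\mu$-approximation property}: a subset $x$ of an element of $\overline M$ is in $\overline M$ whenever $x\cap y\in\overline M$ for all $y\in\overline M$ with $|y|^{\overline M}<\mu$.

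An inaccessible cardinal $\kappa$ is \emph{greatly Mahlo}, or $\kappa^+$-Mahlo, if there is a proper normal filter on $\kappa$ which contains the set of inaccessibles and is closed under the operation $S\mapsto\{\delta: S\cap\delta\text{ is stationary in }\delta\}$, see \cite{BTW}. A supercompact cardinal is a limit of such cardinals. We can now state our results.

\begin{theorem}\label{mainA}
Let $(\kappa_i:i<\vartheta)$ be a sequence of greatly Mahlo cardinals of limit length such that $\kappa_j>\sup_{i<j}\kappa_i$ for all $j$, and let $\sigma$ be its supremum. There is a generic extension in which each $\kappa_i$ is a cardinal, $\kappa_n=\omega_{n+1}$ for $n<\omega$, and $I[\nu^{++}]$ is trivial for every infinite regular $\nu<\sigma$. In particular, $I[\omega_n]$ is trivial for all $n\geq2$.

If $\sigma$ is inaccessible then it remains so. In that case the $V_\sigma$ of the extension is a model of {\rm ZFC} in which $I[\nu^{++}]$ is trivial for every infinite regular $\nu$.
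\end{theorem}

\begin{theorem}\label{mainB}
Let $1\leq n<\omega$, let $\kappa$ be supercompact and let $\lambda>\kappa$ be inaccessible. There is a generic extension in which $\kappa=\omega_{n+1}$, $\lambda=\omega_{n+2}$, and:
\begin{enumerate}
\item $\GM(\omega_{n+1},\omega_n)$ and $\FS(\omega_{n+1},\omega_n)$ hold;
\item $I[\omega_k]$ is trivial for $2\leq k\leq n+1$;
\item if $\lambda$ is supercompact in $V$, then $\GM^+(\omega_{n+2},\omega_n)$ holds.
\end{enumerate}
If $\lambda$ is supercompact and there are infinitely many greatly Mahlo cardinals above it, we can also arrange that $I[\omega_k]$ is trivial for all $k\geq n+4$.
\end{theorem}

A poset is \emph{$\delta$-closed} if descending sequences of length less than $\delta$ have lower bounds. A condition $q\in\Q$ is \emph{strongly generic} for $N$ if every $q'\leq q$ has a \emph{reduction}, that is, some $r\in\Q\cap N$ all of whose extensions in $N$ are compatible with $q'$. Such a $q$ forces that the generic filter meets $N$ in a $V$-generic filter on $\Q\cap N$. The poset $\Q$ is \emph{strongly proper} for $N$ if each element of $\Q\cap N$ has a strongly generic extension. Elementary submodels of $H_\theta$ are always assumed to contain the parameters under discussion.

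\begin{definition}
Let $\delta$ be inaccessible. A \emph{$\delta$-model} is an $N\prec H_\theta$ of size less than $\delta$ such that $\delta_N=N\cap\delta$ is an inaccessible cardinal and $N^{<\delta_N}\subseteq N$. It is \emph{small} if $|N|=\delta_N$. A poset is \emph{$\delta$-tame} if, for all large $\theta$, it is strongly proper for stationarily many small $\delta$-models. It is \emph{$\delta$-mild} if every condition is strongly generic for every $\delta$-model.
\end{definition}

Posets of size less than $\delta$ are $\delta$-mild, and so is $\Col(\nu,{<}\delta)$ for regular $\nu<\delta$. Finite products of $\delta$-mild posets are $\delta$-mild, and the product of a $\delta$-mild and a $\delta$-tame poset is $\delta$-tame. If $\delta$ is Mahlo then the small $\delta$-models are stationary, so $\delta$-mild posets are $\delta$-tame. The next lemma is a variant of Easton's lemma.

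\begin{lemma}\label{easton}
Let $\Q$ be $\delta$-tame and let $\SSS$ be $\delta$-closed. Then $\Q\times\SSS$ preserves the regularity of $\delta$, and every sequence of ordinals of length less than $\delta$ in the extension lies in the extension by $\Q$.
\end{lemma}

\begin{proof}
Suppose $(q,s)$ forces that $\dot f$ maps $\nu<\delta$ into the ordinals. Take a small $\delta$-model $N$ containing these objects for which $\Q$ is strongly proper. Build a descending $\delta_N$-sequence in $\SSS\cap N$, starting with $s$ and meeting all dense sets in $N$, and let $s^*$ be a lower bound. For each $\xi<\nu$ there are densely many $r\in\Q\cap N$ such that $(r,s^*)$ forces $\dot f(\xi)$ to be a specific element of $N$. So if $q^*\leq q$ is strongly generic for $N$, then $(q^*,s^*)$ forces that $\dot f$ has range in $N$ and is computable from the $\Q$-generic filter.
\end{proof}

\section{Terms}

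In this section and the next we fix infinite regular cardinals $\rho<\mu<\kappa<\lambda$, with $\mu$ Mahlo and $\kappa,\lambda$ inaccessible. We also fix a family $\N\subseteq\mathcal P_\kappa(\lambda)$ with the following properties.
\begin{itemize}
\item[(N1)] If $z\in\N$, then $\delta_z=z\cap\kappa$ is an inaccessible cardinal above $\mu$.
\item[(N2)] If $y,z\in\N$ and $\delta_y<\delta_z$, then $|y|<\delta_z$.
\item[(N3)] If $z\in\N$ and $\kappa\leq\beta<\lambda$, then $z\cap\beta\in\N$.
\end{itemize}
A \emph{base} is either an element of $\N$ or an ordinal $z\in[\kappa,\lambda]$. In the second case we put $\delta_z=\kappa$. The \emph{levels} of a base $z$ are the elements of $z\setminus\kappa$. For a level $\alpha$ of $z$ we write $z^\alpha=z\cap(\alpha+1)$. Let
\[
X_z=(z\setminus\kappa)\times\delta_z\times\mu .
\]
The last entry of an element of $X_\lambda$ is its \emph{index}.

\begin{definition}
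$\A$ is the set of partial functions $a$ from $X_\lambda$ to $2$ such that, for every regular $\nu\in[\rho,\mu]$, fewer than $\nu$ elements of the domain of $a$ have index below $\nu$. It is ordered by reverse inclusion.
\end{definition}

We write $a\parallel b$ if $a\cup b$ is a function, in which case $a\cup b\in\A$. We write $a\rest z$ for $a\rest X_z$, and say that $a$ \emph{lives on} $z$ if $a=a\rest z$.

The poset $\A$ is $\rho$-directed closed. If $\delta\in(\rho,\mu]$ is inaccessible, then splitting the indices at $\delta$ gives $\A\cong\A^{<\delta}\times\A^{\geq\delta}$. The second factor is $\delta$-closed. The first is $\delta$-mild: if $N$ is a $\delta$-model and $a\in\A^{<\delta}$, then $a\cap N$ has size less than $\delta_N$, so it belongs to $N$, and it is a reduction of $a$. In particular, $\A$ is $\mu$-mild.

\begin{definition}
Let $\kappa\leq\alpha<\lambda$. The \emph{nodes of level $\alpha$} are:
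\begin{enumerate}
\item the \emph{points} $(\alpha,\xi,\eta)$, where $\xi<\kappa$ and $\eta<\alpha$, of \emph{height} $\xi$;
\item the \emph{models}, namely the bases $y$ with maximum $\alpha$, of \emph{height} $\delta_y$.
\end{enumerate}
The model $\alpha+1$ is the \emph{top} of level $\alpha$. For a node $u$ and a base $z$, we write $u\ins z$ if the height of $u$ is less than $\delta_z$ and either $u$ is a model included in $z$, or $u=(\alpha,\xi,\eta)$ with $\alpha,\eta\in z$. We write $u\inseq z$ if $u\ins z$ or $u=z$.

Two nodes of the same level \emph{cohere} if the following hold. If one of them is a model $v$ and the other, $u$, has smaller height, then $u\ins v$. If they are of the same kind and height, then they are equal.
\end{definition}

Our forcing will add partial surjections $f_\alpha$ from $\kappa$ onto $\alpha$. The point $(\alpha,\xi,\eta)$ says that $f_\alpha(\xi)=\eta$. A model $y$ of level $\alpha$ says that $y\cap\alpha=f_\alpha[\delta_y]$. A term makes such assertions conditionally on the $\A$-generic filter.

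\begin{definition}
Let $t$ be a set of pairs $(u,s)$, where $u$ is a node other than a top and $s\in\A$. We call $s$ the \emph{guard} of the pair. Let $t^+=t\cup\{(\alpha+1,\emptyset):\kappa\leq\alpha<\lambda\}$. We call $t$ a \emph{term} if the following hold.
\begin{itemize}
\item[(T1)] If $(u,s),(v,r)\in t^+$ have the same level and $s\parallel r$, then $u$ and $v$ cohere. If moreover $v$ is a model and $u\inseq v$, then $s\setminus r$ lives on $v$.
\item[(T2)] If $(y,s)\in t$, $y$ is a model and $\beta$ is a level of $y$, then $(y^\beta,s')\in t$ for some $s'\subseteq s$.
\item[(T3)] There are fewer than $\mu$ guards and points in $t$. There is a family of fewer than $\mu$ elements of $\N$ such that each model in $t$ is an initial segment of one of them.
\end{itemize}
\end{definition}

\begin{definition}
An \emph{anchor} for $(u,s)$ in a term $t$ is a pair $(v,r)\in t^+$ such that $v$ is a model of the same level as $u$, $u\inseq v$, $r\subseteq s$, and the following minimality condition holds. If $(w,r')\in t^+$, $w$ is a model of that level, $u\inseq w$ and $r'\parallel s$, then $v\inseq w$.

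For terms $t,t'$, we let $t'\leq^*t$ if $t\subseteq t'$ and every element of $t'\setminus t$ has an anchor in $t$. We write $\T$ for the set of terms with this relation. For $a\in\A$, we let
\[
t/a=\{(u,s\setminus a):(u,s)\in t,\ s\parallel a\}.
\]
\end{definition}

\begin{lemma}\label{basic}
\begin{enumerate}
\item $\T$ is a $\mu$-directed closed partial order.
\item If $t$ is a term then so is $t/a$, and $(t/a)/b=t/b$ for $b\supseteq a$.
\item If $t'\leq^*t$, then $t'/a\leq^*t/a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $t''\leq^*t'\leq^*t$, and $(u,s)\in t''\setminus t'$ has anchor $(v,r)$ in $t'$. If $(v,r)\in t^+$, it is also an anchor in $t$. Otherwise let $(v',r')$ be an anchor for $(v,r)$ in $t$. If a model $w\trianglerighteq u$ of the same level has a guard in $t^+$ compatible with $s$, then $v\inseq w$, and hence $v'\inseq w$. So $(v',r')$ is an anchor for $(u,s)$, and $\leq^*$ is transitive. The union of a directed set of fewer than $\mu$ terms is a lower bound for it.

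For (2) and (3), note that if $s,r\parallel a$, then $s\parallel r$ if and only if $s\setminus a\parallel r\setminus a$. In particular, if $(v,r)$ is an anchor for $(u,s)$ in $t$ and $s\parallel a$, then $(v,r\setminus a)$ is an anchor for $(u,s\setminus a)$ in $t/a$.
\end{proof}

A base $z$ is \emph{present} in $t$ if $(z^\alpha,\emptyset)\in t^+$ for all levels $\alpha$ of $z$. Thus the ordinals in $[\kappa,\lambda]$ are present in every term. Let $t\rest z=\{(u,s)\in t:u\ins z\}$. Suppose $z$ is present in $t$ and $(u,s)\in t$ has level $\alpha\in z$. By (T1), exactly one of the following holds:
\begin{equation}\label{tri}
\begin{gathered}
u\inseq z^\alpha\text{ and $s$ lives on $z^\alpha$};\qquad u\text{ is a model and }z^\alpha\ins u;\\
u\text{ is a point of height at least }\delta_z.
\end{gathered}
\end{equation}

Anchors are needed for the next lemma.

\begin{lemma}[Lifting]\label{lift}
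Let $t$ be a term, let $a\in\A$, and suppose $t'\leq^*t/a$ and $t'/a=t'$. Then there is $t^\sharp\leq^*t$ with $t^\sharp/a=t'$. The term $t^\sharp$ can be chosen canonically so that, if $z$ is present in $t$, then $t^\sharp\rest z$ depends only on $t$, $a\rest z$ and $t'\rest z$.
\end{lemma}

\begin{proof}
Call $(v,r)\in t^+$ a \emph{support} of $(u,s)\in t'\setminus(t/a)$ if $r\parallel a$ and $(v,r\setminus a)$ is an anchor for $(u,s)$ in $t/a$. For every such pair and every support of it, let
\[
\hat s=s\cup r\cup (a\rest v),
\]
and add $(u,\hat s)$ to $t$. Call the result $t^\sharp$. Since $s\subseteq\hat s\subseteq s\cup a$, we have $t^\sharp/a=t'$. There are fewer than $\mu$ possibilities for $a\rest v$, so (T3) holds. If $z$ is present in $t$ and $u\ins z$ has level $\alpha$, then every support $(v,r)$ satisfies $v\inseq z^\alpha$. The last assertion of the lemma follows from this and \eqref{tri}.

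Fix a new pair $(u,\hat s)$ of level $\alpha$, obtained from $(u,s)$ and $(v,r)$. We make two observations.
\begin{itemize}
\item[(a)] $\hat s\setminus r$ lives on $v$.
\item[(b)] Suppose $(w,r')\in t^+$ has level $\beta\in v$, $w\inseq v^\beta$ and $r'\parallel\hat s$. Then $r'\parallel a$ and $r'\cap a\subseteq\hat s$.
\end{itemize}
The first follows from (T1) for $t'$. For the second, take $r_0\subseteq r$ with $(v^\beta,r_0)\in t^+$. By (T1), $r'\setminus r_0$ lives on $v$. Now use that $r\parallel a$ and that $\hat s$ includes both $r$ and $a\rest v$.

We check (T1) for $(u,\hat s)$ and a pair $(w,r')\in t^+$ of level $\alpha$ with $r'\parallel\hat s$. Since $r'\parallel r$, the nodes $w$ and $v$ cohere, and there are three cases.
\begin{itemize}
\item If $w$ is a point of height at least $\delta_v$, there is nothing to check.
\item If $v\ins w$, then $u\ins w$, and $\hat s\setminus r'$ lives on $w$ by (a) and (T1) for $t$.
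\item If $w\inseq v$, then $(w,r'\setminus a)\in(t/a)^+$ by (b), so $w$ and $u$ cohere. If $w$ is a model and $u\inseq w$, then $w=v$ by minimality, and $\hat s\setminus r'$ lives on $w$ as in the previous case. If $u$ is a model and $w\inseq u$, then $r'\setminus\hat s\subseteq(r'\setminus a)\setminus s$ by (b), and this lives on $u$.
\end{itemize}
These cases also show that $(v,r)$ is an anchor for $(u,\hat s)$ in $t$.

Next let $(u',\hat s')$ be another new pair of level $\alpha$, obtained from $(u',s')$ and $(v',r')$, with $\hat s\parallel\hat s'$. Then $u$ and $u'$ cohere, since $t'$ is a term. Suppose $u'$ is a model and $u\inseq u'$. Then $v\inseq v'$ by minimality. Applying (b) to $(u',\hat s')$ gives $r\cap a\subseteq\hat s'$, and also $a\rest v\subseteq a\rest v'\subseteq\hat s'$. Hence $\hat s\setminus\hat s'\subseteq s\setminus s'$, which lives on $u'$.

Finally we check (T2). Suppose $u$ is a model and $\beta$ is a level of $u$. Take $(u^\beta,s')\in t'$ with $s'\subseteq s$. If this pair is in $t/a$, then $s'=r'\setminus a$ for some $(u^\beta,r')\in t$ with $r'\parallel a$, and $r'\subseteq\hat s$ by (b). Otherwise let $(v',r')$ be a support of it. By (T2) for $t$ and minimality, $v'\inseq v^\beta$. Since $r'\subseteq s\cup a$, we get $r'\subseteq\hat s$ from (b). Hence the guard $s'\cup r'\cup(a\rest v')$ of $u^\beta$ in $t^\sharp$ is included in $\hat s$.
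\end{proof}

The following lemma is the reason for using Easton supports in $\A$.

\begin{lemma}[Mixing]\label{mix}
Suppose $z$ is present in $t$, and $t_0,t_1\leq^*t$ satisfy $t_0\rest z=t_1\rest z$. Let $a_0,a_1\in\A$. Then there are $t^*\leq^*t$ and $b_0,b_1\in\A$ such that, for $i<2$,
\[
b_i\supseteq a_i,\qquad b_i\rest z=a_i\rest z,\qquad t^*/b_i\leq^*t_i/b_i .
\]
\end{lemma}

\begin{proof}
Call a pair $(u,s)$ of level $\alpha$ \emph{inner} if $\alpha\in z$ and $u\inseq z^\alpha$, and \emph{outer} otherwise. The inner pairs of $t_0$ and $t_1$ can differ only in pairs $(z^\alpha,r)$ with $r$ living on $z^\alpha$. By \eqref{tri}, adding those of $t_{1-i}$ to $t_i$ gives a term. It is $\leq^*t_i$, with anchors $(z^\alpha,\emptyset)$. So we may assume that $t_0$ and $t_1$ have the same inner pairs.

Let $F\subseteq\N$ witness (T3) for both terms. Let $\xi_\alpha=\delta_z$ for $\alpha\in z$, and $\xi_\alpha=0$ for $\alpha\notin z$. Form a set $Z$ of fewer than $\mu$ levels as follows. Put into $Z$ the level of every outer point of $t_0\cup t_1$. For all $x,x'\in F$, not necessarily distinct, put into $Z$ the least common level $\alpha$ of $x$ and $x'$ with $\xi_\alpha<\min(\delta_x,\delta_{x'})$, if there is one.

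Choose $\iota<\mu$ above $|Z|$, above $\rho$, and above all indices used in $t_0,t_1,a_0,a_1$. For $\alpha\in Z$ let $c_\alpha=(\alpha,\xi_\alpha,\iota)$. None of these coordinates is in $X_z$. For $Y\subseteq Z$ and $i<2$, let $e_i(Y)$ be the constant function with value $i$ on $\{c_\alpha:\alpha\in Y\}$. It belongs to $\A$ by the choice of $\iota$.

For an outer point $u$ of level $\alpha$ let $Y(u)=\{\alpha\}$. For an outer model $u$ let $Y(u)=\{\alpha\in Z:c_\alpha\in X_u\}$. By \eqref{tri}, an outer model $u$ of level $\alpha$ satisfies $\xi_\alpha<\delta_u$. Together with the choice of $Z$ this gives the following.
\begin{itemize}
\item[(a)] If $u,u'$ are outer nodes of $t_0\cup t_1$ of the same level, possibly equal, then $Y(u)\cap Y(u')\neq\emptyset$.
\item[(b)] If $u$ is outer and $v\trianglerighteq u$ is a model of the same level, then $e_i(Y(u))$ lives on $v$.
\end{itemize}

Let $t^*$ consist of the elements of $t$, the common inner pairs, and the pairs $(u,s\cup e_i(Y(u)))$ for $i<2$ and outer $(u,s)\in t_i\setminus t$. By (a), two pairs of the last kind which have the same level and come from different $t_i$ have incompatible guards. Any other two pairs of the same level come from a single $t_i$, and they satisfy (T1) by (b). Condition (T2) holds because $Y(u^\beta)\subseteq Y(u)$ when $u^\beta$ is outer, and (T3) is clear. Enlarging a guard preserves anchors, so $t^*\leq^*t$.

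Each $Y(u)$ is nonempty by (a), so $t^*/e_i(Z)=t_i$. Thus $b_i=a_i\cup e_i(Z)$ is as required.
\end{proof}

\section{Main Forcing}

\begin{definition}
The poset $\PP=\PP(\rho,\mu,\kappa,\lambda,\N)$ consists of the pairs $(a,t)\in\A\times\T$ with $t/a=t$. We let $(a',t')\leq(a,t)$ if $a'\supseteq a$ and $t'\leq^*t/a'$.

For a base $z$, the suborder $\PP_z$ consists of the conditions $(a,t)$ such that $t=t\rest z$, and $a$ and all guards in $t$ live on $z$.
\end{definition}

Thus $\PP=\PP_\lambda$. By Lemma \ref{basic}, each $\PP_z$ is a $\rho$-directed closed partial order. To bound a directed set of conditions $(a_k,t_k)$, take $a=\bigcup_k a_k$ and $t=\bigcup_k t_k/a$. By Lemma \ref{lift}, the map
\[
\pi(a,t)=(a,t/a)
\]
is a projection from $\A\times\T$ onto $\PP$. The first coordinates of a generic filter on $\PP$ form a generic filter on $\A$.

We say that $z$ is \emph{present} in $p=(a,t)$ if it is present in $t$. It is then present in all extensions of $p$. In this case we put $p\rest z=(a\rest z,t\rest z)$, which belongs to $\PP_z$ by \eqref{tri}. A base is present in a filter if it is present in one of its elements.

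\begin{lemma}\label{amalg}
Suppose $z$ is present in $p$.
\begin{enumerate}
\item $p\leq p\rest z$. If $p\leq q$, and either $q\in\PP_z$ or $z$ is present in $q$, then $p\rest z\leq q\rest z$, where $q\rest z=q$ in the first case.
\item If $q\in\PP_z$ and $q\leq p\rest z$, then there is $p'\leq p$ with $p'\rest z=q$.
\end{enumerate}
Consequently, if $z$ is present in a generic filter $G$, then $G\cap\PP_z$ is $V$-generic over $\PP_z$.
\end{lemma}

\begin{proof}
Let $p=(a,t)$.

(1) Every pair in $t\setminus(t\rest z)$ is anchored in $t\rest z$ by a top, so $p\leq p\rest z$. Now suppose $t\leq^*t_1$, and $(u,s)\in(t\rest z)\setminus t_1$ has anchor $(v,r)$ in $t_1$. If $v\ins z$, this is also an anchor in $t_1\rest z$. If not, then by minimality a top is an anchor in $t_1\rest z$. Hence $t\rest z\leq^*t_1\rest z$. Apply this with $t_1=t_q/a$, where $t_q$ is the term of $q$, and recall that the guards in $t_q\rest z$ live on $z$.

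(2) Let $q=(b,t')$ and $t_1=t/(a\cup b)$. Then $t'\leq^*t_1\rest z$. We claim that $p'=(a\cup b,t_1\cup t')$ works. For (T1), consider $(u,s)\in t'$ and $(w,r)\in t_1\setminus t'$ of the same level $\alpha$. Then $u\ins z^\alpha$ and $s$ lives on $z^\alpha$. By \eqref{tri}, $w$ is either a point of height at least $\delta_z$ or a model with $z^\alpha\inseq w$. In both cases (T1) holds. Conditions (T2) and (T3) are clear.

A pair of level $\alpha$ in $t'\setminus t_1$ has an anchor in $t_1\rest z$. If that anchor is not a top, it is also an anchor in $t_1$. If it is a top, then $(z^\alpha,\emptyset)$ is an anchor in $t_1$. So $p'\leq p$, and clearly $p'\rest z=q$.
\end{proof}

\begin{lemma}\label{proper}
\begin{enumerate}
\item Let $x$ be a base, let $N$ be a $\delta_x$-model containing $\PP_x$, and suppose $z=N\cap x\in\N$. Then $\PP_x\cap N=\PP_z$. Every element of $\PP_z$ has an extension in $\PP_x$ in which $z$ is present, and such an extension is strongly generic for $N$.
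\item Let $\delta\in(\kappa,\lambda]$ be inaccessible. Suppose $N\prec H_\theta$ contains $\PP_\delta$, $N^{<\kappa}\subseteq N$, and $\beta=N\cap\delta$ is an ordinal above $\kappa$. Then $\PP_\delta\cap N=\PP_\beta$ and every condition is strongly generic for $N$. Hence $\PP_\delta$ is $\delta$-mild and has the $\delta$-c.c.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (N2) and (T3), a condition in $\PP_x$ is built from fewer than $\delta_x$ ordinals. If it belongs to $N$ then so do these ordinals, and it is in $\PP_z$. Conversely, a condition in $\PP_z$ is built from fewer than $\delta_z$ ordinals of $N$, and so belongs to $N$. Given $(a,t)\in\PP_z$, add to $t$ the pairs $(z^\alpha,\emptyset)$ for all levels $\alpha$ of $z$. The result is a term, and the new pairs are anchored by tops. Strong genericity follows from Lemma \ref{amalg}, whose construction stays within $\PP_x$.

(2) The argument is the same, using that $\beta$ is present in every condition. For the chain condition, note that a maximal antichain which belongs to such an $N$ is included in $N$.
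\end{proof}

Let $G$ be generic over $\PP$. Put $f_\alpha(\xi)=\eta$ if $((\alpha,\xi,\eta),\emptyset)$ belongs to the term of some condition in $G$. By (T1), each $f_\alpha$ is a partial function from $\kappa$ to $\alpha$.

\begin{lemma}\label{generic}
Let $\kappa\leq\alpha<\lambda$.
\begin{enumerate}
\item If $z$ is present in $G$ and $\alpha\in z$, then $z\cap\alpha=f_\alpha[\delta_z]$. In particular, $f_\alpha$ maps onto $\alpha$.
\item Suppose $\delta<\kappa$ has cofinality at least $\mu$ in $V$ and $\delta\notin f_\alpha[\delta]$. Then some model of level $\alpha$ and height $\delta$ is present in $G$.
\item Every ordinal below $\kappa$ has cardinality at most $\mu$ in $V[G]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(a,t)\in\PP$, and suppose $\xi<\kappa$ is not the height of a node of $t$. Among the pairs $(v,r)\in t^+$ with $v$ a model of level $\alpha$ and height greater than $\xi$, choose one of least height. Let $b=a\cup r$. Then $v$ is present in $(b,t/b)$, and $v\inseq w$ for every model $w$ in $t/b$ of level $\alpha$ and height greater than $\xi$. So for any $\eta\in v\cap\alpha$ we can extend $(b,t/b)$ by adding $((\alpha,\xi,\eta),\emptyset)$, with anchor $(v,\emptyset)$. Recall also that the nodes of $t$ have fewer than $\mu$ heights.

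For (1), the inclusion $f_\alpha[\delta_z]\subseteq z$ follows from (T1). Conversely, suppose $z$ is present in $t$, and choose $\xi<\delta_z$ above all heights in $t$ that are less than $\delta_z$. Then $v=z^\alpha$, so any $\eta\in z\cap\alpha$ can be made the value $f_\alpha(\xi)$.

For (2), choose $\xi<\delta$ above all heights in $t$ that are less than $\delta$. Either $v$ has height $\delta$, or $\delta\in v$ and we can force $f_\alpha(\xi)=\delta$.

For (3), let $\zeta<\kappa$ and take $\alpha=\kappa$. We can choose $\xi\in[\zeta,\zeta+\mu)$, and then $\zeta\subseteq v$. By density, the image of $[\zeta,\zeta+\mu)$ under $f_\kappa$ includes $\zeta$.
\end{proof}

We now prove the approximation property for quotients. We allow additional factors, since we intend to take products.

\begin{theorem}\label{approx}
Let $\Q$ be $\mu$-tame and let $\SSS$ be $\mu$-closed. Let $H\times G$ be generic over $(\Q\times\SSS)\times\PP$, let $z$ be a base present in $G$, and put $W_0=V[H][G\cap\PP_z]$. Suppose $C\in V[H][G]$ is a set of ordinals such that $C\cap y\in W_0$ for all $y\in V$ with $|y|^V<\mu$. Then $C\in W_0$.
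\end{theorem}

\begin{proof}
Suppose $(\bar q,\bar s,(\bar a,\bar t))$ forces that $\dot C$ is a counterexample, with $z$ present in $\bar t$. We identify $\dot C$ with its characteristic function. For $q\leq\bar q$ and $a\supseteq\bar a$, let $D(q,a)$ be the set of $(s,t)\in\SSS\times\T$ for which there are an ordinal $\gamma$, some $q'\leq q$, and $b_0,b_1\supseteq a$ with $b_0\rest z=b_1\rest z$, such that
\begin{equation}\label{split}
(q',s,\pi(b_i,t))\Vdash\dot C(\gamma)=i\qquad(i<2).
\end{equation}

\begin{claim}
$D(q,a)$ is dense below $(\bar s,\bar t)$.
\end{claim}

\begin{proof}[Proof of the Claim]
Fix $(s,t)\leq(\bar s,\bar t)$ and let $p=\pi(a,t)$. We first find $\gamma$, $(q',s')\leq(q,s)$ and $p_0,p_1\leq p$ such that $p_0\rest z=p_1\rest z$ and $(q',s',p_i)\Vdash\dot C(\gamma)=i$.

Suppose there are none, and let $H\times G$ be a generic filter containing $(q,s,p)$. We claim that $\gamma\in C$ if and only if some $(q',s',p')\leq(q,s,p)$ with $(q',s')\in H$ and $p'\rest z\in G$ forces $\gamma\in\dot C$. Only one direction needs proof. If $(q',s',p')$ is such a condition but $\gamma\notin C$, take $(q'',s'',p'')\leq(q',s',p)$ in $H\times G$ forcing $\gamma\notin\dot C$. Take $r\in G\cap\PP_z$ below both $p'\rest z$ and $p''\rest z$. By Lemma \ref{amalg}(2), we can extend $p'$ and $p''$ to conditions whose restriction to $z$ is $r$, contrary to our supposition. So the equivalence holds, and it defines $C$ in $W_0$. This is a contradiction.

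Write $p_i=(a_i,t_i')$. Lemma \ref{lift} gives $t_i\leq^*t$ with $\pi(a_i,t_i)=p_i$ and $t_0\rest z=t_1\rest z$. Lemma \ref{mix} then gives $t^*\leq^*t$ and $b_i\supseteq a_i$ with $b_0\rest z=b_1\rest z$ and $\pi(b_i,t^*)\leq p_i$. Thus $(s',t^*)\in D(q,a)$.
\end{proof}

Take a small $\mu$-model $N$ containing all these objects, for which $\Q$ is strongly proper. As in Lemma \ref{easton}, there is $(s^*,t^*)\leq(\bar s,\bar t)$ which lies below an element of $D(q,a)\cap N$ for all $q\leq\bar q$ and $a\supseteq\bar a$ in $N$. Let $q^*\leq\bar q$ be strongly generic for $N$. Since $|N|<\mu$, there are a $\Q\times\SSS\times\PP_z$-name $\dot x$ and a condition
\[
(q_1,s_1,(a_1,t_1))\leq(q^*,s^*,\pi(\bar a,t^*))
\]
forcing $\dot C\cap N=\dot x$.

Let $q\leq\bar q$ be a reduction of $q_1$ in $N$. Let $a=a_1\cap N$. Since $\delta_N$ is regular, $a$ has size less than $\delta_N$, and so $a\in N$. Choose $(s,t)\in D(q,a)\cap N$ above $(s^*,t^*)$, with witnesses $\gamma,q',b_0,b_1\in N$ for \eqref{split}. Let $q_2\leq q_1,q'$. As $a\subseteq b_i\subseteq N$, we have $b_i\parallel a_1$. Put $p_i=\pi(a_1\cup b_i,t_1)$. Then $p_i$ extends both $(a_1,t_1)$ and $\pi(b_i,t)$. Moreover $p_0\rest z=p_1\rest z$, because $b_0\rest z=b_1\rest z$.

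Extend $(q_2,s_1,p_0\rest z)$ in $\Q\times\SSS\times\PP_z$ to a condition $(q_3,s_3,r)$ forcing $\dot x(\gamma)=1-i$, for some $i<2$. By Lemma \ref{amalg}, $r$ and $p_i$ have a common extension $p'$. Then $(q_3,s_3,p')$ forces $\dot C(\gamma)=i$, $\dot x(\gamma)=1-i$ and $\dot C\cap N=\dot x$. Since $\gamma\in N$, this is impossible.
\end{proof}

\section{The Approachability Ideal in $V[G]$}

We first choose the side conditions. Let $\rho<\mu<\kappa<\lambda$ be as before, with $\kappa$ greatly Mahlo. Define $\N$ by recursion on $\delta_z$. A set $z\subseteq\lambda$ is in $\N$ if $\delta_z=z\cap\kappa$ is an inaccessible cardinal in $(\mu,\kappa)$, $|z|=\delta_z$, and for every $\alpha\in z\setminus\kappa$ the set
\[
\{y\in\N:\delta_y<\delta_z,\ y\subseteq z\cap\alpha\}
\]
is stationary in $\mathcal P_{\delta_z}(z\cap\alpha)$. Clearly (N1)--(N3) hold. Let $\PP(\rho,\mu,\kappa,\lambda)$ denote the resulting forcing.

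\begin{lemma}\label{tame}
The poset $\PP=\PP(\rho,\mu,\kappa,\lambda)$ is $\kappa$-tame. If $y\in\N$ and $\alpha$ is a level of $y$, then $\PP_{y\cap\alpha}$ is $\delta_y$-tame.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be a filter witnessing that $\kappa$ is greatly Mahlo. Suppose $\kappa\subseteq Y\subseteq\lambda$ and $|Y|=\kappa$, and let $(Y_\delta:\delta<\kappa)$ be a filtration of $Y$. We show by induction on the order type of $Y$ that $\{\delta:Y_\delta\in\N\}\in\mathcal F$. For $\alpha\in Y\setminus\kappa$, the set $S_\alpha=\{\xi:Y_\xi\cap\alpha\in\N\}$ is in $\mathcal F$ by the induction hypothesis. By normality, for $\mathcal F$-almost all $\delta$, the set $S_\alpha\cap\delta$ is stationary in $\delta$ for every $\alpha\in Y_\delta\setminus\kappa$. For $\mathcal F$-almost all $\delta$ it is also true that $\delta>\mu$ is inaccessible, $Y_\delta\cap\kappa=\delta$, and $(Y_\xi:\xi<\delta)$ is a filtration of $Y_\delta$ by sets of size less than $\delta$. For such $\delta$ we have $Y_\delta\in\N$.

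Now let $x$ be $\lambda$ or $y\cap\alpha$. Take $M\prec H_\theta$ of size $\delta_x$, containing $x$ and any given parameters, with $M^{<\delta_x}\subseteq M$. Let $(M_\xi:\xi<\delta_x)$ be a filtration of $M$. There is a club of $\xi$ such that $M_\xi\cap\delta_x=\xi$ and, if $\xi$ is inaccessible, $M_\xi$ is a small $\delta_x$-model. For stationarily many $\xi$ we have $M_\xi\cap x\in\N$. This follows from the first paragraph if $x=\lambda$, and from the definition of $\N$ otherwise. Now apply Lemma \ref{proper}(1).
\end{proof}

Let $(\kappa_i:i<\vartheta)$ be as in Theorem \ref{mainA}. We define $\nu_j$, the intended predecessor of $\kappa_j$. Let $\nu_0=\omega$ and $\nu_{j+1}=\kappa_j$. For limit $j$, let $\nu_j$ be the least regular cardinal which is at least $\sup_{i<j}\kappa_i$. Put
\[
\PP^j=\Col(\nu_j,{<}\kappa_j)\ \text{ if $j$ is $0$ or a limit},\qquad
\PP^{j+1}=\PP(\nu_j,\kappa_j,\kappa_{j+1},\kappa_{j+2}).
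\]
We force with the full support product of the $\PP^i$. Let $G$ be generic and let $W=V[G]$. We write $\PP^{<i}$, $G^{\leq i}$ and so on for subproducts and their generic filters. We write $\A^{i+1}$ and $\T^{i+1}$ for the posets $\A$ and $\T$ belonging to $\PP^{i+1}$, and $A^{i+1}$ for the induced generic filter on $\A^{i+1}$.

\begin{lemma}\label{cardinals}
For each $i<\vartheta$, the poset $\PP^{<i}$ is $\kappa_i$-mild and $\PP^{\leq i}$ is $\kappa_i$-tame. Every sequence of ordinals of length less than $\kappa_i$ in $W$ belongs to $V[G^{\leq i}][A^{i+1}]$. In $W$, the infinite regular cardinals below $\sigma$ are exactly the $\nu_i$, and $\kappa_i=\nu_i^+$.
\end{lemma}

\begin{proof}
If $i=j+1$ and $j$ is a successor, then $|\PP^{<j}|<\kappa_i$, and $\PP^j$ is $\kappa_i$-mild by Lemma \ref{proper}(2). In all other cases $|\PP^{<i}|<\kappa_i$. So $\PP^{<i}$ is $\kappa_i$-mild, and $\PP^{\leq i}$ is $\kappa_i$-tame by Lemma \ref{tame} or by the mildness of the L\'evy collapse.

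The whole product is a projection of
\[
(\PP^{\leq i}\times\A^{i+1})\times(\T^{i+1}\times\PP^{>i+1}).
\]
The first factor is $\kappa_i$-tame and the second is $\kappa_i$-closed. Lemma \ref{easton} gives the statement about sequences and the regularity of $\kappa_i$.

Let $j$ be a limit. If $\nu_j$ were singular in $W$, its cofinality would be less than $\kappa_i$ for some $i<j$. A cofinal map would then be added by $\PP^{\leq i}\times\A^{i+1}$, which has size less than $\nu_j$. So $\nu_j$ remains regular. Finally, the cardinals strictly between $\nu_i$ and $\kappa_i$ are collapsed, either by the L\'evy collapse or by Lemma \ref{generic}(3).
\end{proof}

Fix $i=j+1$. Write $\mu=\kappa_j$, $\kappa=\kappa_i$, $\lambda=\kappa_{i+1}$, $\PP=\PP^i$ and $\Q=\PP^{<i}$. For an ordinal $\delta\in(\mu,\kappa]$, let $\Q_\delta=\PP^{<j}\times(\PP^j)_\delta$ if $j$ is a successor, and $\Q_\delta=\Q$ otherwise. If $\delta$ is inaccessible, then $\Q_\delta$ is $\delta$-mild.

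\begin{lemma}\label{twostep}
Let $z$ be a base present in $G^i$, and let $\delta=\delta_z$. Let $K$ be $V[G^{\leq i}]$-generic over a $\mu$-closed poset $\SSS\in V$. Put
\[
W_0=V[G^{\leq i}\cap(\Q_\delta\times\PP_z)][K].
\]
If $C\in V[G^{\leq i}][K]$ is a set of ordinals and $C\cap y\in W_0$ for all $y\in V$ with $|y|^V<\mu$, then $C\in W_0$.
\end{lemma}

\begin{proof}
The poset $\Q=\PP^{\leq j}$ is $\mu$-tame, so Theorem \ref{approx} gives
\[
C\in V[G^{<i}][G^i\cap\PP_z][K].
\]
If $j$ is not a successor, we are done. If $j=k+1$, apply Theorem \ref{approx} again, this time to $\PP^j$ and its base $\delta$. The additional factors are $\PP^{\leq k}$, which is $\kappa_k$-tame, and $\PP_z\times\SSS$, which is $\kappa_k$-closed because $\nu_j=\kappa_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
By Lemma \ref{cardinals}, the double successors of the infinite regular cardinals below $\sigma$ in $W$ are the $\kappa_{j+1}$. So we keep the notation above and show that $I[\kappa]$ is trivial. Let $\bar d=(d_\xi:\xi<\kappa)\in W$ be a sequence of bounded subsets of $\kappa$. Write $A=A^{i+1}$, and note that $\A^{i+1}$ is $\mu$-closed.

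By Lemma \ref{cardinals}, each $d_\xi$ has a $\Q\times\PP\times\A^{i+1}$-name $\dot d_\xi\in V$. Working in $W$, choose for each $\eta\in d_\xi$ a condition in $G^{\leq i}\times A$ which forces $\eta\in\dot d_\xi$. Since $\lambda$ is regular in $W$, there is $\alpha\in(\kappa,\lambda)$ such that the $\PP$-parts of all chosen conditions lie in $\PP_\alpha$. For each $\xi$, the $\PP$-parts chosen for $d_\xi$ involve fewer than $\kappa$ ordinals, all below $\alpha$. As $f_\alpha$ maps onto $\alpha$, there is a club $E\subseteq\kappa\setminus(\mu+1)$ of ordinals $\delta$ with the following properties.
\begin{itemize}
\item $\delta\notin f_\alpha[\delta]$.
\item For $\xi<\delta$, the conditions chosen for $d_\xi$ have $\Q$-parts in $\Q_\delta$. Their $\PP$-parts involve only heights below $\delta$ and ordinals in $f_\alpha[\delta]$.
\end{itemize}

Let $\delta\in E$ have cofinality $\mu$ in $W$. We show that $\delta\notin B(\bar d)$. By Lemma \ref{generic}, some model $y$ of level $\alpha$ and height $\delta$ is present in $G^i$, and $z=y\cap\alpha$ equals $f_\alpha[\delta]$. Let
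\[
W_0=V[G^{\leq i}\cap(\Q_\delta\times\PP_z)][A].
\]
For $\xi<\delta$, the set $d_\xi$ consists of those $\eta$ which are forced into $\dot d_\xi$ by a condition in $(G^{\leq i}\cap(\Q_\delta\times\PP_z))\times A$. Hence $d_\xi\in W_0$.

Suppose $c$ witnesses that $\delta\in B(\bar d)$. Then $c\in V[G^{\leq i}][A]$ by Lemma \ref{cardinals}. Every subset of $\delta$ of size less than $\mu$ is bounded in $\delta$, and every proper initial segment of $c$ is in $W_0$. So $c\in W_0$ by Lemma \ref{twostep}, and $\delta$ is singular in $W_0$.

On the other hand, $W_0$ is a generic extension of $V$ by
\[
\bigl(\Q_\delta\times\PP_z\times(\A^{i+1})^{<\delta}\bigr)\times(\A^{i+1})^{\geq\delta}.
\]
The first factor is $\delta$-tame by Lemma \ref{tame}, and the second is $\delta$-closed. By Lemma \ref{easton}, $\delta$ is regular in $W_0$. This contradiction shows that $I[\kappa]$ is trivial.

Finally, suppose $\sigma$ is inaccessible. By Lemma \ref{cardinals}, for each $\gamma<\sigma$ all $\gamma$-sequences of ordinals in $W$ lie in a single extension of $V$ by a poset of size less than $\sigma$. So $\sigma$ remains inaccessible.
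\end{proof}

\begin{remark}\label{first}
In proving that the ideals $I[\kappa_{j+1}]$ are trivial, we used only that $\PP^0$ is $\kappa_0$-mild and has size at most $\kappa_0$. In particular, we may omit $\PP^0$. Then Lemma \ref{easton} shows that all Mahlo cardinals below $\kappa_0$ are preserved. So $I[\mu^+]$ can also be trivial for a weakly inaccessible $\mu$.
\end{remark}

\section{Guessing Models in $V[G]$}

Let $n$, $\kappa$ and $\lambda$ be as in Theorem \ref{mainB}. Choose greatly Mahlo cardinals $\kappa_0<\dots<\kappa_{n-1}=\mu$ below $\kappa$, and put $\kappa_n=\kappa$ and $\kappa_{n+1}=\lambda$. Let $\PP^0,\dots,\PP^{n-1}$ be as in \S4, and let $\Q$ be their product. For the last factor we need different side conditions.

Following \cite{Ma} and \cite{MV}, call a $\kappa$-model \emph{Magidor} if its transitive collapse is $H_{\theta'}$ for some regular $\theta'$. By Laver's theorem \cite{La}, there is $h:\kappa\to\kappa$ such that for each regular $\theta>\kappa$ some $|H_\theta|$-supercompactness embedding $j$ with critical point $\kappa$ satisfies $j(h)(\kappa)\geq|H_\theta|$. Call a Magidor $\kappa$-model $N$ \emph{good} if $\delta_N>\mu$, $\delta_N$ is closed under $h$, and $|N|\leq h(\delta_N)$. By considering $j[H_\theta]$, we see that the good models are stationary in $\mathcal P_\kappa(H_\theta)$.

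Fix a bijection $e:\lambda\to H_\lambda$, and let
\[
\N=\{N\cap\beta:\ \kappa\leq\beta\leq\lambda,\ N\prec(H_\lambda,\in,e)\text{ is good}\}.
\]
This family satisfies (N1)--(N3). If $\theta>\lambda$ and $N\prec H_\theta$ is good and contains $e$, then $N\cap H_\lambda$ is good, so $N\cap\lambda\in\N$. Put
\[
\PP=\PP^n=\PP(\nu_{n-1},\mu,\kappa,\lambda,\N),\qquad \R=\Q\times\PP,\qquad\R_\beta=\Q\times\PP_\beta .
\]
Let $G$ be generic over $\R$, let $G_\beta=G\cap\R_\beta$, and let $W=V[G]$.

By Lemma \ref{proper}, $\R$ has the $\lambda$-c.c.\ and is strongly proper for good models. So it preserves $\lambda$ and $\kappa$. The proof of Lemma \ref{cardinals} applies to all $i<n$. Together with Lemma \ref{generic}, it shows that $\mu=\omega_n$, $\kappa=\omega_{n+1}$ and $\lambda=\omega_{n+2}$ in $W$. Lemma \ref{twostep} did not depend on the choice of $\N$ for $\PP$, so it holds for $i=n$.

\begin{lemma}\label{guess}
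Let $\kappa<\beta\leq\lambda$, and let $N\prec H_\theta$ be a Magidor $\kappa$-model containing $\R_\beta$. Suppose $z=N\cap\beta$ is in $\N$ and is present in the $\PP$-part of $G$. Then $N[G_\beta]$ is $\mu$-guessing in $W$.
\end{lemma}

\begin{proof}
By Lemmas \ref{proper} and \ref{amalg}, $N\cap\R_\beta=\Q_{\delta_z}\times\PP_z$, and $g=G_\beta\cap N$ is $V$-generic over this poset. So $N[G_\beta]\cap V=N$. If $H_{\theta'}$ is the transitive collapse of $N$, it follows that the transitive collapse of $N[G_\beta]$ is $H_{\theta'}^{V[g]}$.

Suppose $x\in W$ is a subset of an element of $H_{\theta'}^{V[g]}$ and is $\mu$-approximated by this model. Using a bijection in the model, we may assume that $x$ is a bounded subset of $\theta'$. Then $x\cap y\in V[g]$ for all $y\in V$ of size less than $\mu$. By Lemma \ref{twostep}, with $\SSS$ trivial, $x\in V[g]$. Hence $x\in H_{\theta'}^{V[g]}$.
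\end{proof}

\begin{lemma}\label{strong}
Let $\kappa<\beta<\theta<\lambda$, where $\theta$ is regular in $V$ and $\R_\beta\in H_\theta^V$. Then $H_\theta^V[G_\beta]$ is strongly $\mu$-guessing in $W$. This is witnessed by a chain of elementary submodels whose traces on $\kappa$ are the points of cofinality $\mu$ of a club.
\end{lemma}

\begin{proof}
Here $H_\theta$ is computed in $V$. Choose $\alpha\in(\theta,\lambda)$ with $H_\theta\cup\{\theta\}\subseteq e[\alpha]$. For $\delta<\kappa$ let
\[
K_\delta=e[f_\alpha[\delta]]\cap H_\theta .
\]
These sets form a continuous increasing chain with union $H_\theta$. Let $E$ be a club of $\delta<\kappa$ such that $\delta\notin f_\alpha[\delta]$ and $\theta,\beta,\R_\beta\in e[f_\alpha[\delta]]$.

Suppose $\delta\in E$ has cofinality $\mu$. By Lemma \ref{generic}, there is a good $N\prec(H_\lambda,\in,e)$ with $\delta_N=\delta$ and $\alpha\in N$, such that $N\cap(\alpha+1)$ is present in the $\PP$-part of $G$ and $N\cap\alpha=f_\alpha[\delta]$. By elementarity, $N\cap e[\alpha]=e[N\cap\alpha]$. So $\theta\in N$ and $K_\delta=N\cap H_\theta$. Thus $K_\delta\prec H_\theta$ is a Magidor $\kappa$-model containing $\R_\beta$, and $K_\delta\cap\beta=N\cap\beta$ is present. By Lemma \ref{guess}, $K_\delta[G_\beta]$ is $\mu$-guessing. It has size $\mu$ in $W$, and its trace on $\kappa$ is $\delta$.

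The models $K_\delta[G_\beta]$, for $\delta\in E$ of cofinality $\mu$, form the required chain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
(1) By the $\lambda$-c.c., each $X\in H_\lambda^W$ belongs to some $H_\theta^V[G_\beta]$ as in Lemma \ref{strong}. A final segment of the chain given there witnesses $\FS(\kappa,\mu)$ for $X$.

Next let $\theta>\lambda$ be a large regular cardinal, let $\dot F$ name a function from $[H_\theta^W]^{<\omega}$ to $H_\theta^W$, and let $r\in\R$. Take a much larger $\theta^*$ and a good $N^*\prec H_{\theta^*}$ containing these objects. Put $N=N^*\cap H_\theta$. By Lemma \ref{proper}, $r$ has an extension in which $N\cap\lambda$ is present. This extension is strongly generic for $N^*$, so it forces that $N[G]=N^*[G]\cap H_\theta^W$ is closed under $\dot F$ and has trace $\delta_N$ on $\kappa$. By Lemma \ref{guess}, it also forces that $N[G]$ is $\mu$-guessing. Hence $\GM(\kappa,\mu)$ holds.

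(2) The ideal $I[\kappa]$ is trivial by $\FS(\kappa,\mu)$. For $1\leq i<n$, the proof of Theorem \ref{mainA} shows that $I[\kappa_i]$ is trivial. Indeed, it uses nothing about the side conditions of $\PP^{i+1}$ except that $\kappa_{i+1}$ remains regular.

(3) Suppose $\lambda$ is supercompact, and let $\theta$, $\dot F$ and $\theta^*$ be as above. Take a Magidor $\lambda$-model $M^*\prec H_{\theta^*}$ containing these objects. Let $M=M^*\cap H_\theta$ and $\beta=M\cap\lambda$, and let $H_{\theta'}^V$ be the transitive collapse of $M$. By Lemma \ref{proper}(2), $M\cap\R=\R_\beta$ and every condition is strongly generic for $M^*$. Hence $M[G]$ is closed under $\dot F^G$ and has trace $\beta$ on $\lambda$. The collapsing map fixes $\R_\beta$ pointwise, so the transitive collapse of $M[G]$ is $H_{\theta'}^V[G_\beta]$. Pull back the chain from Lemma \ref{strong} to $M[G]$. Its members keep their transitive collapses, so they remain $\mu$-guessing. Thus $M[G]$ is strongly $\mu$-guessing, and $\GM^+(\lambda,\mu)$ holds.

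For the last assertion, let $\kappa_0'<\kappa_1'<\cdots$ be greatly Mahlo cardinals above the supercompact cardinal $\lambda$. By \cite{La}, after a preparatory forcing of size $\lambda$ we may assume that $\kappa$ and $\lambda$ remain supercompact in all extensions by $\lambda$-directed closed forcing. Let $\mathbb U$ be the product of \S4 for $(\kappa_m':m<\omega)$, with $\nu_0=\lambda$ in place of $\omega$. It is $\lambda$-directed closed.

Let $U$ be generic over $\mathbb U$. Define $\R$ in $V[U]$, using a bijection $e\in V$, and force with it. Then (1)--(3) hold in the final model. Since $V$ and $V[U]$ have the same $H_\lambda$, the poset $\R$ belongs to $V$. So the final model is a generic extension of $V$ by $\R\times\mathbb U$. As $|\R|=\lambda<\kappa_0'$, we may absorb $\R$ into the first factor of $\mathbb U$. By Remark \ref{first}, $I[\kappa_m']$ is trivial for all $m\geq1$. Since $\kappa_m'=\omega_{n+3+m}$, this completes the proof.
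\end{proof}

\end{document}
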